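# A polynomial translation from alternating parity automata to alternating weak automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every alternating parity automaton on infinite words with $n$ states and $d$ priorities has an equivalent alternating weak automaton with $O(n^3d^2\log n)$ states, and hence with $O(n^5\log n)$ states. The best previous bound, due to Daviaud, Jurdziński and Lehtinen, was quasi-polynomial. The proof is elementary. Combined with the recent polynomial-time price search, the construction also gives a polynomial-time translation, provided that transition formulas may share subformulas.

## 1. Introduction

### Previous results

How many states does an alternating weak automaton need in order to simulate an alternating parity word automaton with $n$ states and $d$ priorities?

- Kupferman and Vardi gave $O(n^2)$ for Büchi and co-Büchi automata [KV01], and $n^{d+O(1)}$ in general [KV98].
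- Boker and Lehtinen [BL18] gave the first quasi-polynomial bound.
- Daviaud, Jurdziński and Lehtinen [DJL19] gave $O((ndL)^2)$, where $L\ge n$ is the number of leaves of an $(n,d/2)$-universal tree. This is polynomial for $d=O(\log n)$, and is $n^{O(\log(d/\log n))}$ for $d=\omega(\log n)$.

To our knowledge, the last bound is the best known for general $d$. Better universal trees cannot make it polynomial [CDF+19]. The best known lower bound is $\Omega(n\log n)$; see [KV01].

In 2026, finite parity games were shown to be solvable in polynomial time. The algorithms rest on a recursive price search due to OpenAI, developed further by Fearnley, by Hajiaghayi and Mittal, and by Comin; we follow the account in [Com26]. An algorithm for finite games does not by itself give a translation of automata, because the acceptance game on a word is infinite and need not be periodic.

### New results

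**Theorem 1.** *Every alternating parity automaton on infinite words with $n\ge2$ states and $d$ priorities can be effectively translated into an equivalent alternating weak automaton with $O(n^3d^2\log n)$ states. In particular, $O(n^5\log n)$ states always suffice. The bounds do not depend on the alphabet.*

This improves the bound of [DJL19] for every $d$, since that bound is never below order $n^4d^2$. Weak automata are both Büchi and co-Büchi automata, so Theorem 1 also gives polynomial translations into those classes.

Like the main theorem of [DJL19], Theorem 1 counts states. Its transition formulas may be exponentially large. The next theorem removes this drawback, at the price of a much larger exponent. It relies on the price search, which we state in Section 7 and do not reprove. Theorem 1 does not rely on it.

**Theorem 2.** *There is a deterministic polynomial-time translation from alternating parity word automata to equivalent alternating weak automata, where transitions are represented by positive formulas with shared subformulas (monotone circuits).*

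### Method and credits

The weak automaton maintains an infinite set of *markers*, which are positions of the input word. It makes polynomially many queries. Each query plays a weak game from every marker, selects an answer that occurs infinitely often, and keeps only the markers that give this answer. The selected answer depends only on the tail of the word. It can therefore be consulted at any position, and need not be stored in the state. As a result, the costs of successive queries add rather than multiply.

Each player's winning strategy has a potential that takes only $O(nd)$ values. The queries push down candidate upper bounds on these potentials at the markers. After $O(n^2d)$ queries, the winner from every state at every remaining marker is known.

Several ingredients come from earlier work.

- The potentials are a numerical form of the lazy progress measures of [Kla91, KV01, DJL19], with exponential weights as in [Jur98].
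- Choosing a query for which every answer contradicts many candidates follows Chen, Li and Yannakakis [CLY24].
- Prices, demands and the use of a convex objective are adapted from OpenAI's price search [Com26, §4].
- The weighting of candidates is the weighted-majority method [LW94].

The main new ingredients are the marker queries of Section 4 and their implementation at additive cost in Section 6.

## 2. Preliminaries

An alternating parity automaton is a tuple $\mathcal A=(Q,q_{\rm in},\Sigma,\delta,\pi)$. Each $\delta(q,b)$ is a formula built from states using $\wedge$ and $\vee$, and $\pi:Q\to\{0,\dots,d-1\}$ assigns priorities. The constants true and false are represented by absorbing states $\top$ and $\bot$, of priorities $0$ and $1$. The *transition graph* has an edge $q\to q'$ if $q'$ occurs in some $\delta(q,b)$. The automaton is *weak* if priorities are constant on every cycle of this graph.

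The *acceptance game* on $w=w_0w_1\cdots$ has positions $(i,q)\in\mathbb N\times Q$, and $(i,q)$ has priority $\pi(q)$. At $(i,q)$, Eve picks a set of states satisfying $\delta(q,w_i)$. Adam picks a state $q'$ in that set, and play moves to $(i+1,q')$.

We write $+1$ for Eve and $-1$ for Adam, and say that player $(-1)^c$ *owns* priority $c$. A play is won by the owner of the largest priority seen infinitely often.

Let $W_i$ be the set of states $q$ such that Eve wins from $(i,q)$. These are the states that *accept* the suffix $w_{\ge i}$. The automaton accepts $w$ if $q_{\rm in}\in W_0$. We have
$$q\in W_i\iff W_{i+1}\text{ satisfies }\delta(q,w_i).\tag{1}$$

We use two classical facts.

- **Positional determinacy** [EJ91, Zie98]. In a parity game with finitely many priorities, every position is won by one of the players. Each player has a single positional strategy that wins from all of that player's winning positions.
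- **Dualization** [MS87]. Exchanging $\wedge$ with $\vee$ and complementing the acceptance condition complements the language of every state.

Fix $\mathcal A$ and let $n=|Q|$. By closing gaps between priorities we may assume $d\le n+1$. Put
$$K=nd+1,\qquad B=2K.$$

For a word $w$ and a player $\sigma$, fix a positional winning strategy as above. Let $G^\sigma$ be the graph whose vertices are the positions $(i,q)$ won by $\sigma$, and whose edges are the moves $(i,q)\to(i+1,q')$ allowed by the strategy. Every infinite path in $G^\sigma$ is won by $\sigma$.

## 3. Potentials with few values

A *ladder* is a set of $K$ integers $1=t_1<\dots<t_K$, called *rungs*, such that every gap $t_{i+1}-t_i$ belongs to $\{2B^c:0\le c<d\}$. There are $d^{K-1}$ ladders, and every rung is at most $B^d$.

**Lemma 3.** *For every word and every player $\sigma$, there are a ladder and a map $y^\sigma$ from the vertices of $G^\sigma$ into that ladder with the following property. Let $x_0x_1\cdots$ be an infinite path in $G^\sigma$. Put $c_k=\max_{i\le k}\pi(x_i)$ and $c_\infty=\max_k c_k$. Then:*

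*(P1) For every $k$, we have $y^\sigma(x_k)-y^\sigma(x_0)>-B^{c_k}$.*

*(P2) If $-\sigma$ owns $c_\infty$, then $y^\sigma(x_k)-y^\sigma(x_0)>B^{c_\infty}$ for all sufficiently large $k$.*

*Proof.* For a set $X$ of vertices, let $\operatorname{wd}(X)$ be the largest number of pairwise vertex-disjoint infinite paths inside $X$. An infinite path meets every sufficiently late layer $\{i\}\times Q$. Hence the widths of pairwise disjoint sets sum to at most $n$.

**Ranks.** We define functions $r_{d-1},\dots,r_0$ on the vertices, in that order. Write $r_{\ge c}=(r_{d-1},\dots,r_c)$, and similarly $r_{>c}$. We compare these vectors lexicographically.

If $\sigma$ owns $c$, put $r_c=0$. Otherwise, partition the vertices into *classes* according to $r_{>c}$. For a class $C$, let $H$ be the subgraph induced by the vertices of $C$ of priority at most $c$. For $x\in H$, let $H[x]$ be the set of vertices reachable from $x$ in $H$, including $x$. Put
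$$r_c(x)=\max\bigl(\{0\}\cup\{\operatorname{wd}(H[u]):u\in H[x],\ \pi(u)=c\}\bigr).$$
For $x\in C\setminus H$, put $r_c(x)=0$.

On a class $C$, the function $r_c$ takes at most $\operatorname{wd}(C)+1$ values. So $r_{\ge c}$ takes at most $n$ more values than $r_{>c}$. The full vector $r=r_{\ge0}$ therefore takes at most $K$ values.

**Claim A.** *If $x\to x'$ is an edge and both ends have priority at most $c$, then $r_{\ge c}(x')\le r_{\ge c}(x)$.*

Suppose the two vectors differ, and let $c'\ge c$ be the largest index at which they do. Then $x$ and $x'$ lie in the same graph $H$ in the definition of $r_{c'}$. Since $H[x']\subseteq H[x]$, we get $r_{c'}(x')\le r_{c'}(x)$. This proves Claim A.

**Claim B.** *If $-\sigma$ owns $c=c_\infty$, then $r_{\ge c}(x_k)<r_{\ge c}(x_0)$ for all sufficiently large $k$.*

Otherwise, by Claim A, $r_{\ge c}$ is constant on the path. The path then lies in a single graph $H$ from the definition of $r_c$, and $r_c$ has a constant value $h$ on it. Choose $i$ with $\pi(x_i)=c$. Then $1\le\operatorname{wd}(H[x_i])\le h$.

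Let $k\ge i$. Since $r_c(x_k)=h\ge1$, some $u\in H[x_k]$ has priority $c$ and satisfies $\operatorname{wd}(H[u])=h$. Both $H[u]$ and the path $x_kx_{k+1}\cdots$ lie in $H[x_i]$. They must intersect, since otherwise $\operatorname{wd}(H[x_i])\ge h+1$.

Thus, for every $k\ge i$, the graph $H$ contains a path from $x_k$, through a vertex of priority $c$, to some $x_{k'}$ with $k'>k$. Concatenating such paths gives an infinite path in $G^\sigma$ won by $-\sigma$. This contradiction proves Claim B.

**Numbers.** List the values of $r$ in decreasing order as $\rho_1>\rho_2>\cdots$. Put $t_1=1$ and $t_{i+1}=t_i+2B^c$, where $c$ is the largest index at which $\rho_i$ and $\rho_{i+1}$ differ. Extend this sequence to a ladder arbitrarily. Put $y^\sigma(x)=t_i$ when $r(x)=\rho_i$.

If $r_{\ge c}(x')<r_{\ge c}(x)$, then some gap between the two rungs is at least $2B^c$, so
$$y^\sigma(x')-y^\sigma(x)\ge2B^c.$$
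If $r_{\ge c}(x')=r_{\ge c}(x)$, then every gap between them is at most $2B^{c-1}$, so
$$|y^\sigma(x')-y^\sigma(x)|\le2(K-1)B^{c-1}<B^c.$$
Now (P1) follows from Claim A, and (P2) from Claim B. ∎

We put $y^\sigma(i,q)=-\infty$ at positions that $\sigma$ does not win.

## 4. Queries

Fix a word $w$. Let $M\subseteq\mathbb N$ be an infinite set of *markers*, let $p\in\mathbb Q^Q$ be a *price vector*, and let $\theta\in\mathbb Q$ be a *threshold*.

The *test game* $\mathcal T(M,p,\theta)$ has configurations $(i,q,c)\in\mathbb N\times Q\times\{0,\dots,d-1\}$. The players move as in the acceptance game. When $q'$ is chosen, the next configuration is $(i+1,q',\max(c,\pi(q')))$. A configuration $(i,q,c)$ is a *stop* if
$$i\in M\quad\text{and}\quad(-1)^c\,(p(q)-\theta)\le-B^c.\tag{2}$$
If the play visits a stop, the owner of $c$ at the first stop **loses**. Otherwise, the owner of the eventual value of $c$ **wins**. This is a parity game with terminal positions, so it is determined. For convenience, we regard plays as continuing after a stop, with no effect on the winner.

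Lowering $\theta$ can only remove stops at which Eve loses and add stops at which Adam loses. Therefore
$$\text{if Eve wins from a configuration for }\theta,\text{ she wins from it for every }\theta'\le\theta.\tag{3}$$

**The query $p$ on $M$.** For $j\in M$ and $v\in Q$, let $s^{(j)}(v)\in\{\pm1\}$ be the winner of $\mathcal T(M,p,p(v))$ from $(j,v,\pi(v))$. Fix an order on $Q$. The *answer* to the query is the lexicographically largest $s\in\{\pm1\}^Q$ that equals $s^{(j)}$ for infinitely many $j\in M$. The *new marker set* is the infinite set
$$M'=\{j\in M:s^{(j)}=s\}.$$

A *demand* of player $\sigma$ is a vector $a\in(\mathbb Z\cup\{-\infty\})^Q$. Its *support*, $\operatorname{supp}a$, is the set of coordinates at which it is finite. We say that $(p,s)$ *contradicts* this demand *at $v$* if
$$v\in\operatorname{supp}a,\qquad a(v)-\sigma p(v)=\max_q\bigl(a(q)-\sigma p(q)\bigr),\qquad s(v)\ne\sigma.$$

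**Lemma 4.** *Let $a$ be a demand of $\sigma$ such that $y^\sigma(j,q)\le a(q)$ for all $j\in M$ and $q\in Q$. Let the query $p$ on $M$ give the answer $s$ and the new marker set $M'$. If $(p,s)$ contradicts $a$ at $v$, then $y^\sigma(j,v)<a(v)$ for all $j\in M'$.*

*Proof.* Suppose that $y^\sigma(j,v)=a(v)$ for some $j\in M'$. This value is finite, so $(j,v)$ is a vertex of $G^\sigma$. Let $\sigma$ follow the fixed positional strategy in $\mathcal T(M,p,p(v))$, starting from $(j,v,\pi(v))$.

Any resulting play has configurations $(j+k,q_k,c_k)$. The positions $x_k=(j+k,q_k)$ form a path in $G^\sigma$, and $c_k$ is as in Lemma 3. Whenever $j+k\in M$, the maximality of $v$ and the hypothesis on $a$ give
$$\sigma\bigl(p(q_k)-p(v)\bigr)\ \ge\ a(q_k)-a(v)\ \ge\ y^\sigma(x_k)-y^\sigma(x_0).\tag{4}$$

If $\sigma$ owns $c_k$, then (4) and (P1) show that the configuration is not a stop. So $\sigma$ wins if the play visits any stop.

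If $-\sigma$ owns $c_\infty$, then (4) and (P2) show that the play is at a stop at every sufficiently late marker. Since $M$ is infinite, a play without stops must have $c_\infty$ owned by $\sigma$. So $\sigma$ wins such a play too.

Hence $s(v)=s^{(j)}(v)=\sigma$, a contradiction. ∎

An *$R$-round controller* specifies, for each $t<R$, a price vector $p_t$ as a function of the earlier answers $s_0,\dots,s_{t-1}$. It also specifies an output $W\subseteq Q$ as a function of all $R$ answers.

To run a controller on $w$, start with $M_0=\mathbb N$. The query $p_t$ on $M_t$ gives $s_t$ and $M_{t+1}$. The controller is *correct* if, on every word,
$$W_j=W\qquad\text{for all }j\in M_R.$$

## 5. A controller with $O(n^2d)$ rounds

**Lemma 5.** *Let $(a_e)_{e\in E}$ be demands of Eve and $(a'_f)_{f\in F}$ demands of Adam, where $E$ and $F$ are finite and nonempty. Suppose that $\operatorname{supp}a_e\cap\operatorname{supp}a'_f\neq\emptyset$ for all $e$ and $f$. Let $\mu$ and $\nu$ be rational probability distributions on $E$ and $F$. Then there is $p\in\mathbb Q^Q$ such that, for every $s\in\{\pm1\}^Q$,*
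$$\mu\{e:(p,s)\text{ contradicts }a_e\}+\nu\{f:(p,s)\text{ contradicts }a'_f\}\ge1.$$

*Proof.* Consider
$$\Phi(p)=\sum_e\mu(e)\max_q\bigl(a_e(q)-p(q)\bigr)+\sum_f\nu(f)\max_q\bigl(a'_f(q)+p(q)\bigr).$$
For each pair $(e,f)$, the sum of the two maxima is at least $a_e(v)+a'_f(v)$, where $v$ lies in both supports. Averaging over pairs shows that $\Phi$ is bounded below. Minimizing $\Phi$ is therefore a feasible, bounded, rational linear program. Let $p$ be a rational minimizer.

Fix $s$, and let $\alpha$ and $\beta$ be the two probabilities in the statement. Increase $p$ by a sufficiently small $\varepsilon>0$ on the set $U=\{v:s(v)=+1\}$.

- The maximum for $e$ falls by $\varepsilon$ if all its maximizers lie in $U$, that is, if $a_e$ is not contradicted. Otherwise it is unchanged.
- The maximum for $f$ rises by $\varepsilon$ if some maximizer lies in $U$, that is, if $a'_f$ is contradicted. Otherwise it is unchanged.

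By minimality of $p$, we have $-\varepsilon(1-\alpha)+\varepsilon\beta\ge0$. Thus $\alpha+\beta\ge1$. ∎

**Proposition 6.** *There is a computable correct controller with $R=88nK$ rounds.*

*Proof.* An *expert* is a pair $e=(L^+,L^-)$ of ladders. For each expert and each player $\sigma$, the controller keeps a demand
$$a_e^\sigma\in(L^\sigma\cup\{-\infty\})^Q.$$
Initially every coordinate is the top rung. After a query, every coordinate at which the demand is contradicted is lowered by one rung. The bottom rung is lowered to $-\infty$. All these data are functions of the answers received so far.

Put
$$D_e=\operatorname{supp}a_e^+,\qquad C_e=Q\setminus\operatorname{supp}a_e^-.$$
The sets $D_e$ only shrink, and the sets $C_e$ only grow. An expert is *alive* while $C_e\subseteq D_e$.

**One expert is always right.** Given $w$, let $e^*$ be the pair of ladders supplied by Lemma 3. After $t$ rounds,
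$$y^\sigma(j,q)\le a^\sigma_{e^*}(q)\qquad\text{for all }\sigma,\ q,\text{ and }j\in M_t.$$
This holds initially. Lemma 4 preserves it, because $y^\sigma$ takes its values in $L^\sigma\cup\{-\infty\}$. Since $y^\sigma$ is finite exactly where $\sigma$ wins, it follows that
$$C_{e^*}\subseteq W_j\subseteq D_{e^*}\qquad\text{for all }j\in M_t.\tag{5}$$
In particular, $e^*$ stays alive.

**A measure of disagreement.** Give the $i$-th rung height $i$, and give $-\infty$ height $0$. Let the *weight* of $e$ be $\lambda(e)=2^h$, where $h$ is the sum of the heights of its $2n$ coordinates. Weights never increase. An expert loses at least half its weight whenever one of its demands is contradicted. The weight of a set of experts is the sum of their weights.

Fix a linear order $\preceq$ on the subsets of $Q$ that extends inclusion. An ordered pair $(e,f)$ of alive experts, possibly equal, is a *conflict* if $D_e\succ C_f$. In that case $D_e\not\subseteq C_f$, so the supports of $a^+_e$ and $a^-_f$ intersect. No update creates a new conflict. Define the nonnegative integer
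$$\Psi=\sum_{(e,f)\text{ a conflict}}\lambda(e)\lambda(f).$$

Suppose that $\Psi=0$. Then $D_e\preceq C_f\preceq D_f$ for all alive $e$ and $f$, so all these sets equal one set $W$. By (5), $W_j=W$ at every current marker. The controller uses $p=0$ in all remaining rounds and outputs this $W$. This is correct because marker sets only shrink. An answer sequence that leaves no expert alive arises from no word, and the output on it is arbitrary.

**Choosing a query when $\Psi>0$.** In this step, all sets of experts consist of alive experts. Let $\Lambda$ be the total weight of the alive experts. Let $X$ be a weighted median of the sets $D_e$, so that both $\{e:D_e\succeq X\}$ and $\{e:D_e\preceq X\}$ have weight at least $\Lambda/2$. Since $C_f\preceq D_f$, the set $\{f:C_f\preceq X\}$ also has weight at least $\Lambda/2$.

Every conflict $(e,f)$ satisfies $D_e\succ X$ or $C_f\prec X$. Hence
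$$\Psi\le\Lambda\bigl(\lambda\{e:D_e\succ X\}+\lambda\{f:C_f\prec X\}\bigr).$$
Each of the two products
$$\{e:D_e\succ X\}\times\{f:C_f\preceq X\},\qquad\{e:D_e\succeq X\}\times\{f:C_f\prec X\}$$
consists of conflicts, and their product weights sum to at least $\Psi/2$. So one of them, say $E\times F$, satisfies $\lambda(E)\lambda(F)\ge\Psi/4$.

Apply Lemma 5 to $(a_e^+)_{e\in E}$ and $(a_f^-)_{f\in F}$, with distributions proportional to $\lambda$. The controller queries the resulting price vector.

Whatever the answer, the contradicted experts carry at least half the weight of $E$ or at least half the weight of $F$. The contribution of $E\times F$ to $\Psi$ therefore falls by at least a quarter. No other term increases. Thus $\Psi$ falls by at least $\Psi/16$.

**Number of rounds.** Since $d\le n+1\le2^n$, initially
$$\Psi\le\bigl(d^{2K}\,2^{2nK}\bigr)^2\le2^{8nK}.$$
As $(15/16)^{11}<1/2$, after at most $88nK$ rounds we have $\Psi<1$, and hence $\Psi=0$. ∎

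## 6. From a controller to a weak automaton

The experts serve only to define the controller. The automaton needs states only for computing the answers.

**Proposition 7.** *Let $m=\lceil\log_2(n+1)\rceil$. A correct $R$-round controller yields a weak automaton equivalent to $\mathcal A$ with at most $2+R(2ndm+4n)+2n$ states.*

### 6.1 Adding states that consult earlier states

A *library* is a weak automaton, without an initial state, whose states come in dual pairs $x,\bar x$, one of which is $\top,\bot$. The transitions of $\bar x$ are obtained from those of $x$ by exchanging $\wedge$ with $\vee$ and replacing every state by its dual. The priorities of $x$ and $\bar x$ have opposite parity. By dualization, $x$ and $\bar x$ accept complementary languages.

Let $T_i$ be the set of library states that accept $w_{\ge i}$. A quantity depending on $w$ and $i$ is *available* if it is a fixed function of $T_i$, the same function for all $w$ and $i$.

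Let $Z$ be a set of new states, with priorities. A *guarded transition* for $z\in Z$ is a positive formula $\gamma(z,w,i)$ over $Z\cup\{\top,\bot\}$ that is determined by $w_i$ and by the values of available quantities at $i$ and $i+1$. The *guarded game* is played like the acceptance game, using $\gamma(z,w,i)$ at position $(i,z)$.

Draw an edge $z\to z'$ whenever $z'$ occurs in some $\gamma(z,w,i)$. We call the guarded transitions *weak* if priorities are constant on every cycle of this graph.

**Lemma 8.** *Given weak guarded transitions on $Z$, the library extends to a library with $2|Z|$ more states, in which $z\in Z$ accepts $w_{\ge i}$ if and only if Eve wins the guarded game from $(i,z)$.*

*Proof.* By (1), applied to the library, $T_i$ is determined by $w_i$ and $T_{i+1}$. So we may write the guarded transition as $\gamma(z,b,T)$, where $b=w_i$ and $T=T_{i+1}$. Put $\gamma(z,b,T)=\bot$ for pairs $(b,T)$ that never arise. Give $z$ the ordinary transition
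$$\delta'(z,b)=\bigvee_T\Bigl(\gamma(z,b,T)\wedge\bigwedge_{x\in T}x\Bigr),$$
where $T$ ranges over the sets containing exactly one state from each old dual pair. This formula has the following property.

> $(*)$ Replacing the old states in $T_{i+1}$ by true, and the other old states by false, turns $\delta'(z,w_i)$ into a formula equivalent to $\gamma(z,w,i)$.

Suppose that Eve wins the guarded game. Her winning strategy never offers $\bot$. In the acceptance game, she adds $T_{i+1}$ to each set she offers. By $(*)$, this is a legal move. If Adam ever picks an old state, that state accepts the remaining suffix, and Eve wins from there. Otherwise the play is a winning play of the guarded game.

Conversely, a winning strategy in the acceptance game offers, at $(i,z)$, no old state outside $T_{i+1}$. By $(*)$ and monotonicity, the states of $Z$ that it offers, together with $\top$, satisfy $\gamma(z,w,i)$. This gives a winning strategy in the guarded game.

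Finally, add the dual of each new state, with priority one higher. Old states have no transitions to new ones, and there are no transitions between $Z$ and its dual copy. So the result is weak. ∎

### 6.2 Proof of Proposition 7

Start with the library $\{\top,\bot\}$. We maintain the following invariant:

> After $t$ rounds, the answers $s_0,\dots,s_{t-1}$ and the truth value of "$i\in M_t$" are available.

It holds for $t=0$. Assume it holds for $t$. Then $p=p_t$ is also available. Write $M=M_t$.

**Step 1: solve the test games.** Sort the $n$ prices, and repeat the largest as needed to obtain thresholds $\theta_1\le\dots\le\theta_{2^m-1}$. For a configuration $x$, let $\operatorname{val}(x)$ be the number of indices $k$ for which Eve wins $\mathcal T(M,p,\theta_k)$ from $x$. By (3), she wins for $\theta_k$ exactly when $k\le\operatorname{val}(x)$.

We make the $m$ binary digits of $\operatorname{val}(i,q,c)$ available for all $(q,c)$, starting with the most significant. Suppose that the first $h<m$ digits are available. Then so are
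$$u(x)=\lfloor\operatorname{val}(x)/2^{m-h}\rfloor\qquad\text{and}\qquad k(x)=(2u(x)+1)\,2^{m-h-1}.$$
The next digit is $1$ exactly when Eve wins from $x$ for the threshold $\theta_{k(x)}$.

Introduce $nd$ new states $\langle q,c\rangle$, where $\langle q,c\rangle$ has priority $c$. At position $i$, put $x=(i,q,c)$ and define the guarded transition of $\langle q,c\rangle$ as follows.

- If $x$ is a stop for $\theta_{k(x)}$, the transition is $\bot$ when $c$ is even and $\top$ when $c$ is odd.
- Otherwise, take $\delta(q,w_i)$. For each state $q'$ in it, put $c'=\max(c,\pi(q'))$ and $x'=(i+1,q',c')$. Replace $q'$ by
$$\begin{cases}\top&\text{if }u(x')>u(x),\\ \langle q',c'\rangle&\text{if }u(x')=u(x),\\ \bot&\text{if }u(x')<u(x).\end{cases}$$

These transitions are weak, because $c$ never decreases.

As long as a play stays among the new states, $u$ is constant, and so is $k$. If $u(x')>u(x)$, then $\operatorname{val}(x')>k(x)$. If $u(x')<u(x)$, then $\operatorname{val}(x')<k(x)$. The guarded game from $x$ is therefore $\mathcal T(M,p,\theta_{k(x)})$, with some configurations replaced by their true winners.

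This replacement does not change the winner from $x$: up to the first stop, a winning strategy visits only configurations won by its player. So Lemma 8 makes the next digit available. All $m$ digits together cost $2ndm$ states.

**Step 2: select the answer and the markers.** The vector $s^{(i)}$, for $i\in M$, is now available. Let $v_1,\dots,v_n$ be the fixed order on $Q$, and put $N_0=M$. For $k=1,\dots,n$, put $s(v_k)=+1$ if infinitely many $j\in N_{k-1}$ have $s^{(j)}(v_k)=+1$, and put $s(v_k)=-1$ otherwise. Then let
$$N_k=\{j\in N_{k-1}:s^{(j)}(v_k)=s(v_k)\}.$$
This procedure gives $s=s_t$ and $N_n=M_{t+1}$.

Suppose that membership in $N_{k-1}$ is available. Introduce a state $g$ of priority $0$ and a state $f$ of priority $1$. The transition of $g$ is $g\wedge f$. The transition of $f$ at position $i$ is $\top$ if $i\in N_{k-1}$ and $s^{(i)}(v_k)=+1$, and is $f$ otherwise. These transitions are weak.

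From **every** position, Eve wins from $g$ exactly when $s(v_k)=+1$. By Lemma 8, $s(v_k)$ becomes available, and hence so does membership in $N_k$. Step 2 costs $4n$ states in total, and it restores the invariant.

**Step 3: finish.** After $R$ rounds, the output $W$ and membership in $M_R$ are available. Add a copy $\hat q$ of each $q\in Q$, with priority $1$. At a position in $M_R$, its transition is $\top$ if $q\in W$ and $\bot$ otherwise. At any other position $i$, its transition is $\delta(q,w_i)$ with each state replaced by its copy. By Lemma 8, this costs $2n$ states.

Since the controller is correct, at a marker $i$ the state $\hat q$ accepts $w_{\ge i}$ exactly when $q\in W_i$. By (1) and backward induction from the first marker, the same holds at position $0$. Taking $\hat q_{\rm in}$ as the initial state gives an automaton equivalent to $\mathcal A$. ∎

**Proof of Theorem 1.** Propositions 6 and 7 give an equivalent weak automaton with at most
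$$2+2n+88\,n(nd+1)\bigl(2nd\lceil\log_2(n+1)\rceil+4n\bigr)=O(n^3d^2\log n)$$
states. Every step of the construction is effective. The bound $O(n^5\log n)$ follows from $d\le n+1$. ∎

## 7. A polynomial-time construction

A polynomial-time translation solves finite parity games in polynomial time [DJL19], so it needs an ingredient of that strength. We use OpenAI's search for the extremal-price model, as presented and refined by Comin [Com26, §§4–6]. We need only the special case in which all demands of a hypothesis are positive and concern the same sign $\sigma$.

**Price search (cited result).** *There is a deterministic procedure that, given $n=|Q|$ and an integer $V\ge1$, runs in time polynomial in $n$ and $\log V$. It adaptively submits price vectors $p\in\mathbb Q^Q$, receives answers $s\in\{\pm1\}^Q$, and outputs a vector $x\in\mathbb Q^Q$. For each $\sigma$, and each demand $a\in(\{1,\dots,V\}\cup\{-\infty\})^Q$ of $\sigma$ that is never contradicted during the run, the output satisfies $\sigma x(v)\ge a(v)$ for all $v$.*

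By imposing its time bound and adding dummy queries, we may assume that the procedure makes the same polynomial number of queries on every answer sequence.

**Proof of Theorem 2.**

*The controller.* Run the price search $4nK+1$ times in succession, with $V=B^d$. Answer its queries as in Section 4, without resetting the markers between runs. Output the set $W$ of states $v$ for which a majority of the runs return $x(v)>0$. The prices and the output are computable from the answers in time polynomial in $n$.

To prove correctness, fix a word and put
$$a_t^\sigma(v)=\max_{j\in M_t}y^\sigma(j,v).$$
Each of these $2n$ quantities is nonincreasing in $t$ and takes at most $K+1$ values. By Lemma 4, if $(p_t,s_t)$ contradicts $a_t^\sigma$ at $v$, then $a_{t+1}^\sigma(v)<a_t^\sigma(v)$. So in all but at most $2nK$ runs, both demands stay constant and are never contradicted.

Consider such a run, with demands $a^+,a^-$ and output $x$. Let $j\in M_R$ and $v\in Q$, and let $\sigma$ be the winner from $(j,v)$. Then
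$$\sigma x(v)\ge a^\sigma(v)\ge y^\sigma(j,v)\ge1.$$
Thus a majority of the runs give the true winner at $(j,v)$. Hence $W=W_j$, and the controller is correct.

*The transitions.* Proposition 7 gives a weak automaton with polynomially many states. It remains to replace the large disjunction in Lemma 8 by a small circuit.

Every case distinction in Section 6.2 is decided by a polynomial-time function of $T_i$ and $T_{i+1}$. Indeed, it suffices to simulate the controller, sort the prices, and compare rationals of polynomial bit length. Each case condition therefore has a Boolean circuit that can be constructed in polynomial time.

Push all negations to the inputs, which at most doubles the number of gates. For the letter $b$, replace the input literals as follows.

| Literal | Replacement |
|---|---|
| $x\in T_{i+1}$ | the state $x$ |
| $x\notin T_{i+1}$ | the state $\bar x$ |
| $x\in T_i$ | the existing gate for $\delta'(x,b)$ |
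| $x\notin T_i$ | the existing gate for $\delta'(\bar x,b)$ |

Write each case distinction as a disjunction of terms "condition $\wedge$ outcome". In Step 1, do this separately for the stop test and for each substituted state $q'$.

The resulting monotone circuit satisfies $(*)$, which is all that the correctness argument of Lemma 8 uses. Weakness is preserved, because the conditions mention only old states. Existing gates and their duals are shared, so each extension adds only polynomially many gates per letter. There are polynomially many extensions, and the whole construction takes polynomial time. ∎

## 8. Conclusion

The worst-case state blow-up from alternating parity word automata to alternating weak automata is polynomial. It lies between $\Omega(n\log n)$ and $O(n^5\log n)$, and the exact exponent remains open.

The quasi-polynomial lower bound of [CDF+19] concerns separating automata that read the priorities along a single play. It does not apply here, because our automaton chooses its tests adaptively, using properties of the tail of the input word.
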